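\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\SA}{\mathsf{SA}}
\newcommand{\ISA}{\mathsf{ISA}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Mem}{\mathcal{M}}
\newcommand{\cnt}{\operatorname{count}}
\newcommand{\loc}{\operatorname{locate}}
\newcommand{\acc}{\operatorname{access}}

\title{Suffix Array Sampling is Optimal, Even in the Restore Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a text $T$ of length $n$ over an alphabet of size $\sigma=n^{o(1)}$, we show that a data structure returning any requested entry of the suffix array of $T$, or of its inverse, with $t\le n^{1/100}$ bit probes needs more than $(1+\frac{1}{20t})\,n\lg\sigma$ bits.
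The bound holds for almost all texts and for every way of encoding them.
On binary texts, it matches the sampling trade-off of the FM-index up to a polylogarithmic factor.
It extends to self-indexes that count and locate patterns, and to online algorithms that may overwrite the text.
\end{abstract}

\section{Introduction}
The suffix array~\cite{MM93} is at the core of most full-text indexes.
For a text $T[1..n]$, the entry $\SA[i]$ is the starting position of the $i$-th lexicographically smallest suffix, and the inverse permutation $\ISA$ maps a position to the rank of its suffix.
Each array takes $n\lg n$ bits in plain form, although both are determined by the $n\lg\sigma$ bits of the text.
This article asks how close to $n\lg\sigma$ bits we can get if single entries must remain quickly accessible.
The number of bits in excess of $n\lg\sigma$ is called the \emph{redundancy}.

The standard solution is \emph{sampling}.
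The FM-index~\cite{FM05} and the compressed suffix array~\cite{GV05,Sad03} replace the text with a structure that steps from the rank of a suffix to the rank of its neighbor in the text.
They store the ranks of every $\tau$-th text position, and a query walks to the next sample.
This takes up to $\tau$ steps, and the samples take $\Theta((n/\tau)\lg n)$ bits.
The redundancy needed for the steps themselves can be made far smaller~\cite{Pat08}, which leaves the samples as the bottleneck.

Work on suffix sorting gives reason to hope that a better encoding could remove the samples.
Fischer, I, and K\"oppl~\cite{FIK20} sort $m$ suffixes with $\Oh(m)$ extra words in the \emph{restore model}~\cite{CMR18}, by storing a data structure for longest common extension (LCE) queries inside the space of the text.
They close with questions on time-space trade-offs and on computing selected entries of $\SA$.
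Prezza~\cite{Pre21} then re-encoded the text with only $\Oh(\lg n)$ bits of redundancy such that an LCE query takes $\Oh(\lg n)$ time.
On read-only texts, in contrast, the product of space and LCE query time is $\Omega(n\lg n)$ for large alphabets and $\Omega(n)$ bits of space~\cite{Kos17}.
So re-encoding eliminates the trade-off for \emph{comparing} two suffixes.
We show that it cannot do the same for \emph{ranking} a suffix.

The earlier lower bounds on redundancy closest to ours are the following.
Demaine and L\'opez-Ortiz~\cite{DL03} and G\'al and Miltersen~\cite{GM07} proved trade-offs for substring search in indexes that keep the text verbatim, which excludes the FM-index.
For unrestricted encodings, Golynski~\cite{Gol09} proved a trade-off for searching and retrieving substrings, and P\u{a}tra\c{s}cu and Viola~\cite{PV10} showed that rank queries on a bit vector with $t$ probes of $w$ bits need redundancy $n/w^{\Oh(t)}$.
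Both methods are effective up to about $\lg n/\lg\lg n$ probes.
G\'al and Miltersen~\cite{GM07} also obtained a linear bound on the product of redundancy and time for unrestricted encodings of problems like polynomial evaluation.
It requires the answer vectors of different inputs to be far apart, which fails for suffix arrays.
Upper and lower bounds for $\SA$ and $\ISA$ queries are also the subject of the recent articles~\cite{KK26a,KK26b,Tha26a,Tha26b}.
We know of no previous result ruling out that $n+\Oh(1)$ bits suffice to answer $\SA$ queries on binary texts in polylogarithmic time.

\subsection{Computational Model}
We write $\lg$ for the binary logarithm.
The alphabet is $\Sigma=\{0,\dots,\sigma-1\}$ with $2\le\sigma=n^{o(1)}$, and $n$ is sufficiently large throughout.
We charge only for reading memory.

An \emph{$(S,t)$-scheme} consists of $n$ decision trees, called \emph{queries}.
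Each query adaptively reads at most $t$ bits of a memory string $x\in\{0,1\}^S$ and outputs a number in $[1..n]$.
In a scheme for $\SA$, the string $x$ \emph{represents} $T$ if query $i$ outputs $\SA_T[i]$ on $x$, for every $i$.
Schemes for $\ISA$ are defined in the same way.
A scheme represents $T$ if some memory string does.
There is no restriction on how this string is computed, and the scheme need not give access to the characters of $T$.
In the cell-probe model with cells of $w$ bits, and hence on the word RAM, a query making $t$ probes reads at most $tw$ bits.

\subsection{Proof Outline and Our Results}
If the redundancy is small, then the valid memory strings fill a large part of $\{0,1\}^S$.
By the satisfiability coding lemma of Paturi, Pudl\'ak, and Zane~\cite{PPZ99}, such a set cannot consist of strings in which many single bit flips are exposed by a few probes.
We show that many flips \emph{are} exposed in this way.

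We first fix the number of occurrences of every string of length $k$ in $T$, for $k$ slightly below $\log_\sigma n$.
This is too little information to affect the bound.
Now flip a memory bit that only $\Oh(t)$ queries read.
If the new answers do not form the suffix array of a text with the fixed counts, then four of them already prove this.
Otherwise, we have changed $\Oh(t)$ characters of $T$ without changing any count.
Our main combinatorial result is that, in a random text, every such change touches a small set of \emph{fragile} positions.
The queries for these positions read only $o(n)$ bits altogether, so the second case is rare.
This leads to our main theorem.

\begin{theorem}\label{thmMain}
Let $1\le t\le n^{1/100}$.
An $(S,t)$-scheme for $\SA$ or for $\ISA$ with
\[ S\le\Bigl(1+\frac1{20t}\Bigr)\,n\lg\sigma \]
represents at most an $n^{-1/100}$ fraction of the texts in $\Sigma^n$.
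\end{theorem}

In the cell-probe model, this determines the optimal redundancy up to a factor of $\Oh(\lg^3 n)$ for binary texts.

\begin{corollary}\label{corCell}
A data structure answering $\SA$ queries, or $\ISA$ queries, on all texts with $t$ cell probes has redundancy greater than $n\lg\sigma/(20tw)$, provided that $tw\le n^{1/100}$.
If, moreover, $\sigma=2$, $w=\Theta(\lg n)$, and $t$ exceeds a suitable constant, then the least possible redundancy lies between
\[ \Omega\Bigl(\frac{n}{t\lg n}\Bigr)\qquad\text{and}\qquad\Oh\Bigl(\frac{n\lg n\lg t}{t}\Bigr). \]
For randomized queries that err with probability at most $1/3$, the redundancy is $\Omega(n\lg\sigma/(tw\lg n))$, provided that $tw\le n^{1/101}$.
\end{corollary}

In particular, polylogarithmic query time needs $n/\lg^{\Oh(1)}n$ bits of redundancy, and a redundancy of at most $n^{0.99}/20$ bits forces queries to read $\Omega(n^{1/100})$ bits.
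Since empirical entropies never exceed $\lg\sigma$, the lower bounds also apply to the additive terms of entropy-compressed indexes.
Neither amortization nor rewriting the memory between queries helps.

\begin{theorem}\label{thmRestore}
Let $\sigma$ be a power of two.
Consider a deterministic algorithm that receives $T$ in $n\lg\sigma$ bits of rewritable memory and has $m\ge1$ further words of $w$ bits.
After arbitrary preprocessing, it answers $\SA$ queries (or $\ISA$ queries) online, modifying its memory at will.
For all but an $n^{-1/100}$ fraction of the texts, there are arbitrarily long query sequences in which every query takes
$\Omega\bigl(\min\{n\lg\sigma/(mw^2),\ n^{1/100}/w\}\bigr)$ time.
\end{theorem}

\subsection{Relationship Between Suffix Arrays and Pattern Matching}
A self-index usually offers three queries: $\cnt(P)$ returns the number of occurrences of a pattern $P$, $\loc(P)$ returns the position of an occurrence, and $\acc(p)$ returns $T[p]$.
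On most texts, counting and one of the other two queries suffice to simulate a suffix array or its inverse.

\begin{observation}\label{obsReduction}
Let $\sigma=2$ and $\lambda:=3\lceil\lg n\rceil$, and suppose that the last $\lambda$ characters of $T$ are known.
For all but a $1/n$ fraction of the texts, every $\ISA$ query reduces to $\Oh(\lambda)$ $\cnt$ and $\acc$ queries, and every $\SA$ query reduces to $\Oh(\lambda)$ $\cnt$ and $\loc$ queries.
All patterns have length at most $\lambda$.
\end{observation}
\begin{proof}
The probability that a random text contains a string of length $\lambda$ twice is at most $n^22^{-\lambda}\le1/n$.
Assume that $T$ contains no such string.

To compute $\ISA[p]$, we extract the prefix $P$ of $T[p..]$ of length $\min(\lambda,n-p+1)$.
The suffixes smaller than $T[p..]$ are those smaller than $P$.
Each of them either is a proper prefix of $P$, which we can tell from the last $\lambda$ characters of $T$, or starts with $P[1..a-1]\,0$ for exactly one $a$ with $P[a]=1$.
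The latter are counted with at most $\lambda$ queries.

To compute $\SA[i]$, we extend an initially empty prefix $P$ of the $i$-th smallest suffix, and maintain the range of ranks of the suffixes starting with $P$.
This range consists of $P$ itself (if $P$ is a nonempty suffix), followed by $\cnt(P0)$ suffixes continuing with $0$, followed by those continuing with $1$.
If the wanted suffix is $P$, we return $n-|P|+1$.
Otherwise we continue until $|P|=\lambda$, and return $\loc(P)$.
\end{proof}

Storing the last $\lambda$ characters and applying Theorem~\ref{thmMain} gives the next corollary.
Table~\ref{tabBounds} compares it with the known upper bounds.

\begin{corollary}\label{corIndex}
Suppose that an index for binary texts supports $\cnt$ and at least one of $\loc$ and $\acc$ with $t$ cell probes, for patterns of length at most $3\lceil\lg n\rceil$.
If $tw\le n^{1/101}$, then it takes $n+\Omega(n/(tw\lg n))$ bits.
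\end{corollary}

\begin{table}[t]
\centering
\begin{tabular}{llll}
\toprule
Queries & Probes & Redundancy & Reference\\
\midrule
LCE and $\acc$ & $\Oh(\lg n)$ & $\Oh(\lg n)$ & \cite{Pre21}\\
$\cnt$ & $\Oh(|P|\lg n)$ & $n^{3/4}\lg^{\Oh(1)}n$ & \cite{FM05,Pat08}\\
$\SA$ and $\ISA$ & $t$ & $\Oh(n\lg n\lg t/t)$ & \cite{FM05,Pat08}\\
\midrule
$\SA$ or $\ISA$ & $t$ & $\Omega(n/(t\lg n))$ & Cor.~\ref{corCell}\\
$\cnt$, with $\loc$ or $\acc$ & $t$ & $\Omega(n/(t\lg^2n))$ & Cor.~\ref{corIndex}\\
\bottomrule
\end{tabular}
\caption{Redundancy in bits for binary texts, with $w=\Theta(\lg n)$ and $tw\le n^{1/101}$. The encoding of the text is unrestricted in all rows.}
\label{tabBounds}
\end{table}

\subsection{Outline of this Article}
Section~\ref{secCheck} shows that a wrong suffix array is exposed by four entries.
Section~\ref{secExchange} studies small changes of a text that preserve its substring counts, and bounds the number of fragile positions.
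These two sections do not refer to any data structure.
Section~\ref{secBound} combines them to prove Theorem~\ref{thmMain}, and Section~\ref{secModels} derives Corollary~\ref{corCell} and Theorem~\ref{thmRestore}.

\subsection{Preliminaries}
We write $T[a..b]$ for a substring and $T[a..]$ for a suffix.
A proper prefix of a string is lexicographically smaller than the string.
An \emph{$\ell$-gram} is a string of length $\ell$.
An \emph{$\ell$-window} of a string is an interval of $\ell$ of its positions, and the \emph{content} of the window is the $\ell$-gram found there.
The multiset of $\ell$-grams of a string has one element for each $\ell$-window.

We fix $k$ as the largest multiple of $10$ with $\sigma^k\le n^{0.989}$, and set $D:=\lfloor20n^{1/100}\rfloor$ and $\Lambda:=2kD$.
Since $\sigma=n^{o(1)}$, we have $k\ge10$ and
\begin{equation}\label{eqParams}
\sigma^k=n^{0.989-o(1)},\qquad n^{0.01}\le\Lambda=n^{0.01+o(1)}.
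\end{equation}

\section{Checking Suffix Arrays Locally}\label{secCheck}
The \emph{head} of a position $p$ in $T$ is $T[p..\min(p+k-1,n)]$.
The \emph{profile} of $T$ is the array $L[1..n]$ in which $L[i]$ is the head of $\SA_T[i]$.
Equivalently, it is the sorted list of all heads.
We use three facts.
\begin{enumerate}[label={Fact \arabic*:},ref=\arabic*,leftmargin=*]
\item\label{factChar} $T[p]$ is the first character of $L[\ISA_T[p]]$. Hence two texts with the same profile agree at every position that has the same rank in both.
\item\label{factGrams} Texts with the same profile have the same multiset of $k$-grams.
\item\label{factCount} A profile is determined by the counts of the $k$-grams and the last $k-1$ characters. So there are at most $(n+1)^{\sigma^k}\sigma^{k-1}=2^{\Oh(n^{0.989}\lg n)}$ profiles.
\end{enumerate}

A \emph{claim} is a pair $(i,p)$ of a rank and a position, and it \emph{holds} in $T$ if $\SA_T[i]=p$.
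Both $\SA$ queries and $\ISA$ queries produce claims.
A set of claims is \emph{$L$-consistent} if all of them hold in one text with profile $L$.
The next lemma adapts the suffix array checker of Burkhardt and K\"arkk\"ainen~\cite{BK03} to the case that only the profile is known.

\begin{lemma}\label{lemFour}
Let $\mathcal{C}$ be a set of $n$ claims that contains one claim for each rank, or one claim for each position.
If every subset of at most four claims is $L$-consistent, then $\mathcal{C}$ is $L$-consistent.
\end{lemma}
\begin{proof}
Two consistent claims have the same rank if and only if they have the same position.
Thus $\mathcal{C}=\{(\rho(p),p):1\le p\le n\}$ for a permutation $\rho$.
Define a text $T'$ by letting $T'[p]$ be the first character of $L[\rho(p)]$.

First, $L[\rho(p)]$ is the head of $p$ in $T'$, by downward induction on $p$.
The claim for position $n$ is consistent, so $L[\rho(n)]$ has length one.
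For $p<n$, the claims for $p$ and $p+1$ hold in a common text with profile $L$.
So $L[\rho(p)]$ is the concatenation of $T'[p]$ and $L[\rho(p+1)]$, cut off after $k$ characters, as required.

Second, $\rho(p)<\rho(q)$ implies $T'[p..]<T'[q..]$, by downward induction on $\max(p,q)$.
Take a text $T''$ with profile $L$ in which the claims for $p$, $q$, $p+1$, and $q+1$ hold, omitting a position that exceeds $n$.
Then $T''[p..]<T''[q..]$, and $T''$ agrees with $T'$ at $p$ and $q$ by Fact~\ref{factChar}.
If $T'[p]\ne T'[q]$, we are done.
Otherwise $q<n$, since $T''[q..]$ is not a prefix of $T''[p..]$.
If $p=n$, then $T'[p..]$ is a proper prefix of $T'[q..]$.
If $p<n$, then $T''[p+1..]<T''[q+1..]$, hence $\rho(p+1)<\rho(q+1)$, and the induction hypothesis applies.

Together, $\rho=\ISA_{T'}$, and $T'$ has profile $L$.
\end{proof}

\section{Changes that Preserve the $k$-Grams}\label{secExchange}
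A \emph{neighbor} of $T$ is a text $T'\in\Sigma^n$ that has the same multiset of $k$-grams as $T$, and differs from $T$ in at least one and at most $D$ positions.
For instance, if $T$ contains $U0V$ and $U1V$ at disjoint places with $|U|=|V|=k-1$, then swapping the two middle characters yields a neighbor.
Transformations of this kind were studied by Ukkonen~\cite{Ukk92}.
A random text is determined by its $k$-grams only when $k$ reaches about $2\log_\sigma n$~\cite{DFS94}, more than twice our value.
So we cannot hope to exclude neighbors, and we confine them instead.

The idea is to weigh freedom against coincidences.
A neighbor that differs from $T$ in $b$ separate places has about $n^b$ choices for these places.
We show that it forces about $(1.1b-1)k$ characters of $T$ to be copies of other characters.
The factor $1.1$ makes the coincidences outweigh the choices.

\subsection{Exchanges}
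An \emph{exchange} is a sequence of $b\ge1$ pairs, each consisting of an \emph{old} string $Y_i=U_iX_iV_i$ and a \emph{new} string $Y'_i=U_iX'_iV_i$, with the following properties.
\begin{enumerate}[label={Property \arabic*:},ref=\arabic*,leftmargin=*]
\item\label{propShape} $|U_i|=|V_i|=k-1$ and $|X_i|=|X'_i|\ge1$. The strings $X_i$ and $X'_i$ differ in their first character and in their last character.
\item\label{propBalance} The old strings, taken together, have the same multiset of $k$-grams as the new strings.
\item\label{propSimple} No $(k/5)$-gram occurs twice within one old string.
\end{enumerate}
The exchange is \emph{connected} if each $Y_i$ with $i\ge2$ shares a $(k-1)$-gram with one of $Y_1,\dots,Y_{i-1}$.

\begin{lemma}\label{lemComponent}
Every exchange has a subset of pairs that, in a suitable order, forms a connected exchange.
\end{lemma}
\begin{proof}
Join two indices by an edge if their old strings share a $(k-1)$-gram.
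Every $(k-1)$-gram and every $k$-gram of an old string then belongs to exactly one connected component.
The string $Y'_i$ starts with $U_i$, which belongs to the component of $i$.
Every $k$-gram of $Y'_i$ occurs in an old string, so it lies in the same component as its prefix and its suffix of length $k-1$.
Going through $Y'_i$ from left to right, we see that all its $k$-grams belong to the component of $i$.
Therefore Property~\ref{propBalance} holds within each component.
Take any component, and list it in breadth-first order.
\end{proof}

\subsection{Repeated Windows in an Exchange}
In this subsection we fix a connected exchange with $b$ pairs.
For a string $W$ with $1\le|W|\le k$, let $\mu(W)$ be its number of occurrences in the old strings.
It has equally many occurrences in the new strings, because an occurrence either is a prefix of a $k$-window or lies within some $V_i$.

Order the $\ell$-windows of the old strings first by the index of the string, and then from left to right.
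A window is \emph{repeated} if an earlier window has the same content.
The number of repeated $\ell$-windows is
\[ R_\ell:=\sum_W(\mu(W)-1), \]
where $W$ ranges over the distinct $\ell$-grams of the old strings.

Let $h:=3k/5$ and $h\le\ell<k$.
The \emph{critical} $(\ell+1)$-windows of $Y'_i$ are the windows $[a..a+\ell]$ with $k-\ell\le a\le4k/5$.
There are more than $2k/5$ of them.
Each contains position $k$, and its first $k/5$ positions lie in $U_i$.
The content of a critical window of $Y'_i$ does not occur in $Y_i$: by Property~\ref{propSimple}, an occurrence would have to start at the same position $a$, but $Y_i[k]\ne Y'_i[k]$.

We call an index $i$ \emph{$\ell$-private} if some critical $(\ell+1)$-window of $Y'_i$ has a content $W$ with $\mu(W)=1$.
Let $g_\ell$ be the number of $\ell$-private indices.
The next two lemmas show that there are many repeated windows whether $g_\ell$ is large or small.

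\begin{lemma}\label{lemPrivate}
For $h\le\ell<k$, we have $R_\ell\ge R_{\ell+1}+b-1+g_\ell/2$.
\end{lemma}
\begin{proof}
We use the Rauzy graph~\cite{Rau83} of the old strings.
Its vertices are their $N_\ell$ distinct $\ell$-grams.
Its edges are their $N_{\ell+1}$ distinct $(\ell+1)$-grams, each directed from its prefix to its suffix of length $\ell$.
The underlying undirected graph is connected because the exchange is connected.
Hence the rational vector space of circulations on the edges has dimension $z=N_{\ell+1}-N_\ell+1$.
Each old string has one more $\ell$-window than it has $(\ell+1)$-windows, and so
\[ R_\ell-R_{\ell+1}=b+N_{\ell+1}-N_\ell=b-1+z. \]

It remains to show that $z\ge g_\ell/2$.
Both $Y_i$ and $Y'_i$ spell walks in the graph.
These walks have the same first vertex and the same last vertex, since $\ell\le k-1$.
Let $Z_i$ assign to each edge its number of occurrences in $Y'_i$ minus its number of occurrences in $Y_i$.
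Then $Z_i$ is a circulation, so the matrix with rows $Z_1,\dots,Z_b$ has rank at most $z$.

If $i$ is $\ell$-private, then there is an edge that occurs exactly once in the new strings, namely in $Y'_i$, and exactly once in the old strings, namely in some $Y_{i'}$ with $i'\ne i$.
The column of this edge has $+1$ in row $i$, $-1$ in row $i'$, and zeros elsewhere.
These columns form the incidence matrix of a graph on $[1..b]$ with at least $g_\ell$ non-isolated vertices.
Its rank is the number of edges in a spanning forest, which is at least $g_\ell/2$.
\end{proof}

\begin{lemma}\label{lemShared}
For $h\le\ell<k$, we have $R_{\ell+1}\ge b(k-1-\ell)+(b-g_\ell)k/5$.
\end{lemma}
\begin{proof}
Call an $(\ell+1)$-window of a new string \emph{shared} if its content $W$ has $\mu(W)\ge2$.
For such $W$ we have $\mu(W)-1\ge\mu(W)/2$, so $R_{\ell+1}$ is at least half the number of shared windows.

By Properties~\ref{propShape} and~\ref{propBalance}, the string $U_i$ occurs in the old strings followed by two different characters.
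Likewise, $V_i$ occurs there preceded by two different characters.
So the $2(k-1-\ell)$ windows of $Y'_i$ that lie within $U_i$ or within $V_i$ are shared.
If $i$ is not $\ell$-private, then all critical windows of $Y'_i$ are shared as well, and none of them lies within $U_i$ or $V_i$.
This gives at least $2b(k-1-\ell)+(b-g_\ell)\cdot2k/5$ shared windows.
\end{proof}

We now combine both bounds. Define
\[ K_b:=(b-1)(k-1)+bk/10\qquad\text{and}\qquad q_b:=2\lceil K_b/h\rceil-1. \]

\begin{lemma}\label{lemCover}
There is a set of at most $q_b$ repeated $h$-windows that covers at least $K_b$ positions of the old strings.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eqRh}
R_h\ge(b-1)(k-h)+bk/10.
\end{equation}
If $g_\ell\ge b/2$ for all $\ell\in[h..k-1]$, we sum Lemma~\ref{lemPrivate} over these $k-h=2k/5$ values and obtain~\eqref{eqRh}.
Otherwise, choose $\ell$ with $g_\ell<b/2$.
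Lemma~\ref{lemShared} gives $R_{\ell+1}\ge(b-1)(k-1-\ell)+bk/10$, and Lemma~\ref{lemPrivate} gives $R_h\ge R_{\ell+1}+(b-1)(\ell+1-h)$.
Again \eqref{eqRh} follows.

Any $u\ge1$ distinct $h$-windows of one string cover at least $u+h-1$ positions.
Since the exchange is connected, each of $Y_2,\dots,Y_b$ has a repeated $h$-window.
So the repeated $h$-windows together cover at least $R_h+(b-1)(h-1)\ge K_b$ positions.

Choose an inclusion-minimal set of repeated $h$-windows covering all these positions, and list it in order.
The $a$-th and the $(a+2)$-th window in the list are disjoint, since otherwise the window between them could be dropped.
If the list has at least $q_b$ windows, then its first $q_b$ windows include $\lceil K_b/h\rceil$ disjoint ones and cover at least $K_b$ positions.
If it has fewer, we take the whole list.
\end{proof}

\subsection{Upper Bound on the Number of Fragile Positions}
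The outcome of Lemma~\ref{lemCover} can be described without mentioning the new strings.
A \emph{witness of order $b$} consists of
\begin{itemize}
\item a sequence of $b$ pairwise disjoint intervals of $[1..n]$ with total length at most $\Lambda$, and
\item a sequence of $q_b$ pairs of $h$-windows, each pair consisting of a \emph{source} and a \emph{target}. Pairs may be listed more than once.
\end{itemize}
We order the positions of the witness first by the index of their interval, and then from left to right.
We require that every window lies within one of the intervals, that every source starts before its target in this order, and that the targets cover at least $K_b$ positions.
A text \emph{matches} the witness if every source has the same content as its target.

Borrowing a term that~\cite{FIK20} uses for nodes of parse trees, we call a position $p$ of $T$ \emph{fragile} if
\begin{enumerate}[label=(\alph*)]
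\item\label{fragEnd} $p<k$ or $p>n-k+1$, or
\item\label{fragRepeat} some $(k/5)$-gram occurs twice in $T$ within $[p-\Lambda..p+\Lambda]$, or
\item\label{fragWitness} $p$ lies in an interval of a witness that $T$ matches.
\end{enumerate}

\begin{lemma}\label{lemFragile}
Every neighbor of $T$ differs from $T$ at a fragile position of $T$.
\end{lemma}
\begin{proof}
Suppose that a neighbor $T'$ differs from $T$ only at non-fragile positions.
Split the sorted list of differing positions into groups, starting a new group whenever the distance to the previous position exceeds $2k-2$.
For a group with first position $p$ and last position $p'$, take the interval $[p-k+1..p'+k-1]$.
These intervals are pairwise disjoint, and by~\ref{fragEnd} they lie in $[1..n]$.
Their total length is at most $(2k-1)D\le\Lambda$.

Let $Y_i$ and $Y'_i$ be the substrings of $T$ and $T'$ on the $i$-th interval.
Property~\ref{propShape} holds by construction.
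A $k$-window that does not lie within an interval contains no differing position, and so has the same content in both texts.
Removing these windows from the two equal multisets of $k$-grams gives Property~\ref{propBalance}.
Each interval has length at most $\Lambda$ and contains a non-fragile position, so \ref{fragRepeat} gives Property~\ref{propSimple}.

Lemma~\ref{lemComponent} selects a connected exchange from these pairs.
Take its intervals, use the windows of Lemma~\ref{lemCover} as targets, and use earlier windows with the same contents as sources.
This is a witness that $T$ matches.
Each of its intervals contains a differing position, which is fragile by~\ref{fragWitness}.
This is a contradiction.
\end{proof}

\begin{lemma}\label{lemFew}
The expected number of fragile positions in a uniformly random text is at most $n^{0.96}$.
\end{lemma}
\begin{proof}
Fewer than $2k$ positions satisfy~\ref{fragEnd}.
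Two distinct $(k/5)$-windows have the same content with probability $\sigma^{-k/5}$, even if they overlap.
By~\eqref{eqParams}, the expected number of positions satisfying~\ref{fragRepeat} is therefore at most $n(2\Lambda+1)^2\sigma^{-k/5}\le n^{0.83}$.

For~\ref{fragWitness}, fix a witness of order $b$, and reveal the characters of the text in the order of the witness.
For the text to match, each position covered by a target must repeat the character of a specific position revealed before it.
So the text matches with probability at most $\sigma^{-K_b}$.
There are at most $(n\Lambda)^b$ choices for the intervals, and then at most $\Lambda^{2q_b}$ choices for the windows.
From $K_b=(1.1b-1)k-(b-1)$ and $h=3k/5$ we get
\[ K_b\ge(1.1b-1)k-b\qquad\text{and}\qquad q_b\le\frac{2K_b}{h}+1\le\frac{11b-7}{3}. \]
Hence the expected number of matched witnesses of order $b$ is at most
\[
(n\Lambda)^b\,\Lambda^{(22b-14)/3}\,\sigma^{b-(1.1b-1)k}
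=\sigma^k\Lambda^{-14/3}\bigl(n\,\Lambda^{25/3}\,\sigma^{1-1.1k}\bigr)^b.
\]
By~\eqref{eqParams}, the base of the last power is $n^{1+1/12-1.0879+o(1)}\le n^{-0.004}\le1/2$.
We sum over all $b\ge1$, and note that a witness contains at most $\Lambda$ positions.
The expected number of positions satisfying~\ref{fragWitness} is thus at most
$\sigma^k\Lambda^{-11/3}\le n^{0.989-0.11/3}\le n^{0.953}$.
The three contributions add up to at most $n^{0.96}$.
\end{proof}

\section{The Lower Bound on the Redundancy}\label{secBound}

\subsection{Isolated Memory Strings}
A set $\Mem\subseteq\{0,1\}^S$ has \emph{width at most $\kappa$} if, for every $y\notin\Mem$, there is a set of at most $\kappa$ coordinates on which no string of $\Mem$ agrees with $y$.
A string $x\in\Mem$ is \emph{isolated in direction $e$} if flipping its $e$-th bit gives a string outside $\Mem$.
The following is the satisfiability coding lemma.
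We include its short proof for completeness.
A related statement in terms of entropy is due to Meir and Wigderson~\cite{MW19}.

\begin{lemma}[\cite{PPZ99}]\label{lemPPZ}
If $\Mem\subseteq\{0,1\}^S$ has width at most $\kappa$, then at most $2^{S-I/\kappa}$ of its strings are isolated in $I$ or more directions.
\end{lemma}
\begin{proof}
Assume that $\Mem\neq\emptyset$.
We generate a string of $\Mem$ by assigning the coordinates in a uniformly random order.
If only one value of the current coordinate can be extended to a string of $\Mem$, the step is \emph{forced}, and we choose that value.
Otherwise we toss a fair coin.
For a fixed order, $x\in\Mem$ is generated with probability $2^{-S+f}$, where $f$ is the number of forced steps on the way to $x$.

Let $x$ be isolated in direction $e$, and let $J$ be a set of at most $\kappa$ coordinates that excludes the flipped string from $\Mem$.
Then $e\in J$.
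If $e$ comes last among the coordinates of $J$, then its step is forced, and this has probability at least $1/\kappa$.
If $x$ is isolated in $I$ or more directions, the expectation of $f$ is therefore at least $I/\kappa$.
By convexity, $x$ is generated with probability at least $2^{-S+I/\kappa}$.
These probabilities sum to at most one.
\end{proof}

\subsection{Counting the Represented Texts}
Fix an $(S,t)$-scheme for $\SA$ or $\ISA$ with $t\le n^{1/100}$.
On every memory string, its queries produce $n$ claims.
For a profile $L$, let $\Mem_L$ be the set of memory strings whose claims are $L$-consistent.
In other words, $\Mem_L$ consists of the strings that represent some text with profile $L$.

\begin{lemma}\label{lemWidth}
The set $\Mem_L$ has width at most $4t$.
\end{lemma}
\begin{proof}
Let $y\notin\Mem_L$.
By Lemma~\ref{lemFour}, there are at most four queries whose claims on $y$ are not $L$-consistent.
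They read at most $4t$ bits of $y$, and they produce the same claims on every string that agrees with $y$ on these bits.
\end{proof}

For each represented text $T$, let $x_T$ be a string representing $T$ that has the fewest ones.
This choice ensures that changing a one of $x_T$ to a zero changes at least one answer.

\begin{lemma}\label{lemIsolated}
Let $T$ be a represented text with profile $L$ and with $F$ fragile positions.
Then $x_T$ is isolated in $\Mem_L$ in the directions of all its ones, with at most $n/20+tF$ exceptions.
\end{lemma}
\begin{proof}
Consider the runs of the $n$ queries on $x_T$.
They make at most $nt$ probes in total, so at most $n/20$ bits are read by more than $20t$ queries.
Each fragile position $p$ corresponds to the one query that produces the claim $(\ISA_T[p],p)$, and these $F$ queries read at most $tF$ bits.
The bits of these two kinds are the exceptions.

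Let $e$ be any other bit with $x_T[e]=1$, and let $y$ result from $x_T$ by flipping it.
Suppose that $y\in\Mem_L$, so that $y$ represents a text $T'$ with profile $L$.
Since $y$ has fewer ones than $x_T$, we have $T'\ne T$.

A query that does not read $e$ on $x_T$ produces the same claim on $y$.
So at most $20t\le D$ positions have different ranks in $T$ and $T'$.
By Facts~\ref{factChar} and~\ref{factGrams}, $T'$ is a neighbor of $T$.
Lemma~\ref{lemFragile} yields a fragile position $p$ of $T$ with $T'[p]\ne T[p]$, and Fact~\ref{factChar} shows that $\ISA_{T'}[p]\ne\ISA_T[p]$.
The claim $(\ISA_T[p],p)$ is thus produced on $x_T$ but not on $y$.
Its query must read $e$, contrary to the choice of $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Let $N:=n\lg\sigma$.
By adding bits that are never read, we may assume that $S=\lfloor(1+\frac1{20t})N\rfloor\ge n$.
Call a text \emph{typical} if it has at most $n^{0.98}$ fragile positions.
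By Lemma~\ref{lemFew} and Markov's inequality, at most an $n^{-0.02}$ fraction of the texts is not typical.

We count the represented typical texts $T$ with a fixed profile $L$.
By Fact~\ref{factChar}, their strings $x_T\in\Mem_L$ are distinct.
There are two cases.
\begin{itemize}
\item The string $x_T$ has fewer than $S/3$ ones. There are at most $2^{0.92S}\le2^{S-S/(16t)}$ such strings, since the binary entropy of $1/3$ is below $0.92$.
\item The string $x_T$ has at least $S/3$ ones. By Lemma~\ref{lemIsolated}, it is isolated in at least $S/3-n/20-n^{0.99}\ge S/4$ directions. By Lemmas~\ref{lemPPZ} and~\ref{lemWidth}, there are at most $2^{S-S/(16t)}$ such strings.
\end{itemize}
Moreover,
\[ S-\frac{S}{16t}\le N\Bigl(1+\frac1{20t}\Bigr)\Bigl(1-\frac1{16t}\Bigr)\le N-\frac{N}{80t}\le N-\frac{n^{0.99}}{80}. \]
Summing over the profiles with Fact~\ref{factCount}, the number of represented typical texts is at most
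\[ 2^{\Oh(n^{0.989}\lg n)}\cdot2\cdot2^{N-n^{0.99}/80}=\sigma^n\cdot2^{-\Omega(n^{0.99})}. \]
Altogether, the represented texts form a fraction of at most $n^{-0.02}+2^{-\Omega(n^{0.99})}\le n^{-1/100}$.
\end{proof}

\section{Suffix Array Queries in Text Space}\label{secModels}
It remains to translate Theorem~\ref{thmMain} to the models in which indexes and in-place algorithms are usually stated.
We turn a query algorithm into a decision tree by stopping it, with an arbitrary answer, as soon as it would exceed the allowed number of probes.
The tree is then defined on all memory strings, including those that the algorithm never encounters.

\begin{proof}[Proof of Corollary~\ref{corCell}]
A data structure with $S$ bits and $t$ cell probes is an $(S,tw)$-scheme representing all texts.
Theorem~\ref{thmMain} gives the deterministic lower bounds.

For randomized queries, repeat each query $\Oh(\lg n)$ times and take the majority.
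For each text, all $n$ answers are then correct with probability at least $1/2$.
Hence some fixed outcome of the coin tosses works for at least half of the texts.
We apply Theorem~\ref{thmMain} to the resulting $(S,\Oh(tw\lg n))$-scheme.

The upper bound is known, and we recall how it arises.
For a parameter $c\ge1$, P\u{a}tra\c{s}cu~\cite{Pat08} stores a bit vector of length $n$ with $u$ ones in
$\lg\binom nu+n/((\lg n)/c)^c+n^{3/4}\lg^{\Oh(1)}n$ bits such that rank and select queries take $\Oh(c)$ time.
For $2\le\tau\le n^{1/100}$ and $c=\lceil\lg\tau\rceil$, the last two terms are $\Oh(n/\tau)$.
In the FM-index~\cite{FM05}, use this structure for the Burrows--Wheeler transform and for the bit vector marking the ranks of every $\tau$-th text position.
Store the samples of $\SA$ and $\ISA$ explicitly.
The redundancy is $\Oh((n/\tau)\lg n)$, and a query takes at most $\tau$ steps of $\Oh(\lg\tau)$ probes each.
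Choosing $\tau=\Theta(t/\lg t)$ gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmRestore}]
The state of the algorithm between two queries is a string of $S=n\lg\sigma+mw$ bits, where we count the registers among the $m$ words.
Let
\[ t:=\bigl\lfloor\min\{n\lg\sigma/(20mw),\ n^{1/100}\}\bigr\rfloor. \]
We may assume that $t\ge1$, since the bound is trivial otherwise.
The answer to a query is computed by a decision tree on the state in which the query starts, because a bit that the query has itself overwritten can be looked up without a probe.
Stopping these trees after $t$ probes gives an $(S,t)$-scheme to which Theorem~\ref{thmMain} applies.

Let $T$ be a text that this scheme does not represent, and consider any state that the algorithm reaches on input $T$.
If all $n$ possible queries finished within $t$ probes from this state, then their answers would be correct, and the state would represent $T$.
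So some query reads more than $t$ bits, and takes $\Omega(t/w)$ time.
We pose this query, and repeat the argument with the resulting state.
\end{proof}

\section{Conclusion}
We first showed that suffix arrays can be checked four entries at a time, and that every small change preserving the $k$-grams of a random text must touch one of few positions.
We then combined these properties with the satisfiability coding lemma to obtain a linear lower bound on the product of redundancy and bit probes.
Up to logarithmic factors, no encoding improves on sampling for binary texts and queries reading at most $n^{1/100}$ bits.
In the restore model, this separates comparing suffixes, which needs almost no extra space, from ranking or selecting them.

Several questions remain open.
The exponent $1/100$ comes from Lemma~\ref{lemFew}, and we have not optimized it.
We do not know whether the trade-off holds for all $t\le n$.
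A gap of $\Oh(\lg^3n)$ also remains in Corollary~\ref{corCell}.
One logarithmic factor of it is lost by treating a cell probe as $w$ bit probes.

Our bound concerns the slowest query.
The four queries exposing a flipped bit need not be typical ones, so the proof says nothing about the average cost of a uniformly random query.
Finally, Corollary~\ref{corIndex} relies on counting.
It would be interesting to know whether an index that only locates patterns can have polylogarithmic redundancy and polylogarithmic query time.

\end{document}
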